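\documentclass[11pt]{article}
\usepackage{amsthm, amsmath, amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\epsilon}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Et}{\mathcal{E}_{\triangle}}
\newcommand{\Ec}{\mathcal{E}_{\circ}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\cl}[1]{[#1]}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sZ}{\mathsf{Z}}

\begin{document}

\title{On triangle decompositions of random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if $p\ge(1+\e)\sqrt{\log n/(2n)}$, then asymptotically almost surely all but $O(n)$ edges of the random graph $G_{n,p}$ can be partitioned into triangles. This proves a conjecture of Yuster and locates the sharp threshold. We also show that $\sqrt{3\log n/(2n)}$ is the sharp threshold for a fractional triangle decomposition, as conjectured by Mahabaduge and Simkin. The proof uses no absorbers. Instead, the counting version of the K\L R conjecture is used to bound the influences of the event that a random subgraph has a triangle decomposition.
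\end{abstract}

\section{Introduction}

A \emph{triangle decomposition} of a graph is a partition of its edges into triangles. A graph with such a decomposition must be \emph{divisible}, that is, all its degrees are even and its number of edges is a multiple of three. Kirkman showed in 1847 that this condition is sufficient for complete graphs. Keevash \cite{Ke}, in his proof of the existence of designs, showed that it is sufficient for suitably quasirandom graphs, even when their density is a small negative power of the number of vertices.

For the random graph $G_{n,p}$, which is rarely divisible, it is natural to consider \emph{triangle packings}, that is, families of edge-disjoint triangles. The uncovered edges form the \emph{leave} of the packing. There are two reasons why the leave cannot be too small. First, it has at least $\odd(G_{n,p})/2$ edges, where $\odd(G)$ is the number of vertices of odd degree in $G$. Second, it contains every edge that lies in no triangle, and for small $p$ we expect about $\frac12n^2pe^{-np^2}$ such edges. On the other hand, the nibble method \cite{FR} gives a leave of size $o(n^2p)$ as soon as $np^2\to\infty$. The following conjecture, which goes back to Yuster \cite{Yu} (see also \cite{DKP}), says that much more is true.

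\begin{conjecture}\label{conj}
There is a constant $C$ such that if $p\ge C\sqrt{\log n/n}$, then a.a.s.\ $G_{n,p}$ has a triangle packing whose leave has at most $3n$ edges.
\end{conjecture}

The closest earlier result that we know of is due to Delcourt, Kelly, and Postle \cite{DKP}, who used refined absorption to obtain a leave of size at most $n+O(1)$ for $p\ge n^{-1/3+\e}$. The exponent $1/3$ comes from the need for absorbers of bounded size. More is known about the fractional relaxation, which we discuss in Section~\ref{sec:introfrac}.

We shall deduce Conjecture~\ref{conj} from an exact decomposition theorem. Let us say that a spanning subgraph $F$ of $G_{n,p}$ is \emph{$\eta$-typical} if it has no isolated vertices and each of its edges lies in at least $(1-\eta)np^2$ triangles of $F$ and at most $(1+\eta)np^2$ triangles of $G_{n,p}$.

\begin{theorem}\label{thm:main}
There is an $\eta_0>0$ such that if $np^2\ge\frac12\log n$, then a.a.s.\ every divisible $\eta_0$-typical subgraph of $G_{n,p}$ has a triangle decomposition.
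\end{theorem}

The proof rests on the idea behind the work of Conlon, Gowers, Samotij, and Schacht \cite{CGSS} on the K\L R conjecture, which builds on \cite{CG}: for $p\ge Cn^{-1/2}$, every subgraph of $G_{n,p}$ has a dense model with asymptotically the same density of triangles. We use this to transfer an inequality between two quadratic forms from the dense setting to the sparse one. For this purpose it is essential to have the asymptotic count, and an embedding lemma would not do.

In outline, it is enough to show that most divisible subgraphs containing about half of the edges are decomposable, since then some subgraph and its complement both are. If a small random set of edges is declared optional, this follows from the nibble. We then withdraw the optional edges gradually. The loss in probability is governed by the influences of the event in question. Since the event is preserved by adding a triangle, Russo's formula shows that it is insensitive to triangles, and the transferred inequality shows that it is then insensitive to every small change that respects divisibility.

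Several other ideas are borrowed. Trading one parameter for another by comparing pivotal probabilities is the method of Aizenman and Grimmett \cite{AG}. The use of vertex links is in the spirit of Garland \cite{Ga}, and our division into cases is a discrete form of IMS localization \cite{Si}. The passage from a function to a random colouring is a standard device in quantum information theory \cite{BH,HKP}. We also mention that DeMarco, Hamm, and Kahn \cite{DHK} determined when triangles span the cycle space of $G_{n,p}$, which is the analogue of our problem modulo $2$.

\subsection{Packings with a linear leave}

Our first application proves Conjecture~\ref{conj} with the best possible constant and an asymptotically optimal leave.

\begin{theorem}\label{thm:pack}
For every $\e>0$, if $p\ge(1+\e)\sqrt{\log n/(2n)}$, then a.a.s.\ the smallest leave of a triangle packing of $G_{n,p}$ has $\odd(G_{n,p})/2+o(n)$ edges.
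\end{theorem}

For $p$ bounded away from $1$, this is $(1/4+o(1))n$. If $np\to\infty$ and $p\le(1-\e)\sqrt{\log n/(2n)}$, a routine second moment calculation shows that a.a.s.\ $\omega(n)$ edges lie in no triangle. The threshold is therefore sharp.

\subsection{Exact and fractional decompositions}\label{sec:introfrac}

A \emph{fractional triangle decomposition} is a non-negative weighting of the triangles that gives every edge total weight $1$. Mahabaduge and Simkin \cite{MS} showed that $G_{n,p}$ a.a.s.\ has one for $p\ge n^{-4/11+o(1)}$, and Joos and Smith \cite{JS} improved this to $p\ge n^{-1/2+o(1)}$. Mahabaduge and Simkin conjectured that the sharp threshold is $\sqrt{3\log n/(2n)}$, the point at which edges lying in no triangle disappear. We confirm this and prove an integral counterpart.

\begin{theorem}\label{thm:frac}
For all $\e,\Delta>0$, if $p\ge(1+\e)\sqrt{3\log n/(2n)}$, then a.a.s.\ the following hold.
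\begin{enumerate}
\item[(i)] Every divisible graph obtained from $G_{n,p}$ by deleting a subgraph of maximum degree at most $\Delta$ has a triangle decomposition.
\item[(ii)] $G_{n,p}$ has a fractional triangle decomposition.
\end{enumerate}
\end{theorem}

\section{Triangle decompositions via influences}

In this section, we state a general bound on influences, Theorem~\ref{thm:inf}, and deduce Theorem~\ref{thm:main} from it.

\subsection{Preliminaries}

Throughout, $G=G_{n,p}$ has vertex set $V=\{0,\dots,n-1\}$ and
\[d=np,\qquad D=np^2\ge\tfrac12\log n,\qquad N=nd/2.\]
We identify graphs on $V$ with their edge sets and write $\oplus$ for symmetric difference. Implied constants are absolute unless a subscript says otherwise, and $n$ is large in terms of all constants. Two edges are \emph{neighbours} if they lie in a common triangle of $G$, and distances between edges refer to this relation. We write $A(\cdot)$ for the adjacency matrix and $\mathbf J$ for the all-ones matrix. The following hold a.a.s.
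\begin{enumerate}
\item[(G1)] All degrees are $(1+o(1))d$ and any two vertices have at most $20D$ common neighbours. If $D\le\log^2n$, any three vertices have at most six common neighbours.
\item[(G2)] $\|A(G)-p\mathbf J\|=O(\sqrt d)$, and $\|A(G[N_G(x)])-p\mathbf J\|=O(\sqrt D)$ for every $x\in V$.
\end{enumerate}
The first follows from Chernoff's inequality and the union bound. The second follows from the fact that $\|A(G_{k,p})-p\mathbf J\|=O(\sqrt{kp})$ with probability at least $1-k^{-4}$ whenever $kp\ge\frac14\log k$ \cite[Theorem~5.2]{LR}. We fix a graph $G$ with these properties and with two further a.a.s.\ properties, stated in \eqref{eq:congestion} and Lemma~\ref{lem:model}.

By (G1), for each fixed $\ell\ge3$, there are $O_\ell(d^\ell/n)$ walks of length $\ell$ between any two vertices, equal or not. Now let $F$ be $\eta$-typical, where we always assume that $\eta\le1/200$. The \emph{link} $L_x$ is the graph whose vertices are the edges of $F$ at $x$, two being adjacent if they lie in a triangle of $F$. It is obtained from $G[N_F(x)]$ by deleting a graph of maximum degree at most $2\eta D$, so
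\begin{equation}\label{eq:link}
\|A(L_x)-p\mathbf J\|\le3\eta D .
\end{equation}
The average degree of $G[N_F(x)]$ lies between $(1-\eta)D$ and $p\deg_F(x)+O(\sqrt D)$. Hence $\deg_F(x)\ge(1-2\eta)d$. By (G2), at least $|W|d/4$ edges of $F$ leave each set $W$ of at most $n/2$ vertices.

An \emph{arc} from $u$ to $v$ is a path with four edges and ends $u,v$ if $u\ne v$, and a $4$-cycle through $u$ if $u=v$.

\begin{lemma}\label{lem:arcs}
An $\eta$-typical graph $F$ contains at least $d^4/(12n)$ arcs from $u$ to $v$, for all $u$ and $v$, and each edge lies in $O(d^3/n)$ of them. Given a list of pairs in which each vertex occurs at most $k$ times, choose a uniformly random arc for each pair. Then the expected number of chosen arcs containing any given edge is $O(k/d)$.
\end{lemma}

\begin{proof}
Let $c_u(w)$ and $c'_u(w)$ count the walks of length two from $u$ to $w$ in $F$ and $G$, respectively. By (G1) and (G2), $\sum_w(c'_u(w)-D)^2=o(nD^2)$. Also, $\sum_w(c'_u(w)-c_u(w))\le5\eta nD$. Hence $c_u(w)\ge D/2$ for all but $11\eta n$ vertices $w$, and there are at least $nD^2/5=d^4/(5n)$ walks of length four from $u$ to $v$. Only $O(dD+d^2)=o(d^4/n)$ of them fail to be arcs, and each arc is counted at most twice. An edge at $u$ or $v$ lies in $O(d^3/n)$ arcs. Any other edge lies in $O(d^2/n)$ arcs, and in none unless it meets $N_G(u)\cup N_G(v)$. Summing over the list gives the last assertion.
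\end{proof}

\begin{lemma}\label{lem:sparse}
For every $\e>0$, there is a $\rho>0$ with the following property. Let $R_1,R_2,\dots$ be independent random sets of at most four edges each, with $\sum_i\Pr(a\in R_i)\le\rho$ for every edge $a$. Then, with probability at least $1-n^{-10}$, every edge of $G$ has at most $\e D$ neighbours in $\bigcup R_i$.
\end{lemma}

\begin{proof}
The number of $R_i$ containing a neighbour of a given edge is a sum of independent indicators with mean at most $40\rho D$. It exceeds $\e D/4$ with probability at most $(160e\rho/\e)^{\e D/4}\le n^{-12}$.
\end{proof}

When $D$ is of order $\log n$, we cannot expect a random choice to behave well around every edge. However, the exceptions are well separated.

\begin{lemma}\label{lem:isolated}
For every $\e>0$, there is a $K$ with the following property. Give the edges of $G$ independent random labels. For each triangle $t$ and edge $a\in t$, let $\lambda_{a,t}\in[0,9]$ be a function of the labels of the other two edges of $t$. Call $a$ \emph{deviant} if $\sum_{t\ni a}\lambda_{a,t}$ differs from its mean by more than $\e D$. Then, with probability at least $1-n^{-10}$, there are at most $K$ deviant edges within distance two of any edge.
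\end{lemma}

\begin{proof}
If $D>\log^2n$, Hoeffding's inequality rules out deviant edges altogether. Otherwise, by (G1), two distinct edges have $O(1)$ common neighbours. Given $K$ distinct edges, we may therefore make their sums independent by discarding $O(K)$ terms from each. So all $K$ are deviant with probability at most $(2e^{-c\e^2D})^K$, for an absolute $c>0$. There are at most $n^2O(D^2)^K$ choices to consider, and the union bound succeeds for large $K$.
\end{proof}

We also need two results on hypergraph matchings. The first is due to Aharoni and Haxell \cite{AH}. The second is a special case of the `nibble with reserves' of Delcourt and Postle \cite{DP}.

\begin{theorem}\label{thm:AH}
Let $(\cH_i)$ be a finite family of $r$-uniform hypergraphs. If $\bigcup_{i\in I}\cH_i$ has a matching with more than $r(|I|-1)$ edges for every non-empty $I$, then one can choose pairwise disjoint edges, one from each $\cH_i$.
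\end{theorem}

\begin{theorem}\label{thm:DP}
There is an $\alpha>0$ such that the following holds for all sufficiently large $M$. Let $\cH_1,\cH_2$ be edge-disjoint $3$-uniform hypergraphs, each of maximum degree at most $M$, whose union is linear. Let $A=V(\cH_1)\cap V(\cH_2)$. Suppose that every edge of $\cH_2$ has exactly one vertex in $A$, and that every vertex of $A$ has degree $M$ in $\cH_1$ and at least $M^{1-\alpha}$ in $\cH_2$. Then $\cH_1\cup\cH_2$ has a matching covering $A$.
\end{theorem}

\subsection{The influence bound}

Let $\partial S\in\mathbb F_2^V$ record the parities of the degrees of a graph $S$. The \emph{class} of $S$ is $\cl S=(\partial S,|S|\bmod3)$. Classes add under disjoint union and form a group of order $\Omega=3\cdot2^{n-1}$, whose zero is the class of divisible graphs.

Let $F$ be $\eta$-typical, let $1/3\le q\le2/3$, and let $\mu_q$ be the law of the $q$-random subset $S$ of $F$. For every class $b$, we have
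\begin{equation}\label{eq:equi}
\mu_q(\cl S=b)=(1+o(1/N))/\Omega,
\end{equation}
even after conditioning on the status of up to $30$ edges. To see this, note that the characters of the group are $\omega^{|S|}(-1)^{e_S(W,V\setminus W)}$, with $\omega^3=1$ and $|W|\le n/2$. The mean of such a character has modulus $O(3^{-|W|d/4})$ if $\omega=1$ and $O(0.9^{|F|})$ otherwise. Summed over the non-trivial characters, this is $o(1/N)$.

We write $\nu_q^b$ for $\mu_q$ conditioned on $\cl S=b$. A function $f\colon2^F\to\{0,1\}$ is \emph{triangle-increasing} if $f(S)\le f(S\cup t)$ for every triangle $t\subseteq F\setminus S$.

\begin{theorem}\label{thm:inf}
There are $\eta,\tau,C>0$ such that the following holds. Let $F$ be $\eta$-typical, let $f\colon2^F\to\{0,1\}$ be triangle-increasing, and let $b$ be a class. Then there are weights $w_a=w_a(q)\ge0$ with
\[\int_{1/2-\tau}^{1/2+\tau}\sum_{a\in F}w_a(q)\,dq\le C\]
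and the following properties. Let $|q-1/2|\le\tau$ and $S\sim\nu_q^b$. Let $y,y'\subseteq Y\subseteq F$ with $|Y|\le30$, and put $w(Y)=\sum_{a\in Y}w_a$. Then
\begin{enumerate}
\item[(i)] $|\EE[f(S)\mid S\cap Y=y]-\EE f(S)|\le w(Y)$;
\item[(ii)] if $\cl y=\cl{y'}$, then $\Pr(f(S)\ne f(S\oplus y\oplus y')\mid S\cap Y=y)\le w(Y)$.
\end{enumerate}
\end{theorem}

\subsection{Deducing Theorem~\ref{thm:main} from Theorem~\ref{thm:inf}}

Take $\eta,\tau,C$ from Theorem~\ref{thm:inf}, where we may assume that $\tau\le1/100$. Put $\sigma=\eta/32$, let $\rho$ be sufficiently small in terms of these constants, and let $\eta_0$ be sufficiently small in terms of $\rho$. Let $H$ be divisible and $\eta_0$-typical.

Assign the edges of $H$ independently to sets $U_1,U_2,F$ with probabilities $\sigma,\sigma,1-2\sigma$. For each edge of $H$, classify its triangles by the sets containing their other two edges. One of the resulting counts deviates from its mean by more than $\eta_0D$ with probability exponentially small in $D$, and this event is mutually independent of all but $O(D^2)$ others. By the local lemma, we may fix a partition with no such deviation. In particular, $F$ is $(\eta/4)$-typical.

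Let $U\in\{U_1,U_2\}$ and $b=-\cl U$. For $S\subseteq F$, let $f(S)$ indicate whether $U\cup S$ has a triangle decomposition. This function is triangle-increasing and vanishes outside the class $b$. We shall prove that
\begin{equation}\label{eq:goal}
\frac1{2\tau}\int_{1/2-\tau}^{1/2+\tau}\nu_q^b(f=1)\,dq>\frac12 .
\end{equation}
This suffices. Indeed, as $H$ is divisible, if $S$ has law $\nu_q^{-\cl{U_1}}$, then $F\setminus S$ has law $\nu_{1-q}^{-\cl{U_2}}$. So, for some $S$, both $U_1\cup S$ and $U_2\cup(F\setminus S)$ are decomposable.

\subsubsection{Optional objects}

A \emph{system} is a family $\cZ$ of pairwise edge-disjoint \emph{objects} in $F$, each of which is an arc or a single edge. We identify a subfamily with its union. Let $F_\cZ$ be the set of edges of $F$ in no object, and define
\[f_\cZ(S)=\max_{J\subseteq\cZ}f(S\cup J)\quad(S\subseteq F_\cZ),\qquad \Phi(\cZ)=\EE_J\,\nu_q^{b-\cl J}(f_\cZ=1).\]
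Here $J$ is a uniformly random subfamily of $\cZ$ and the measures are on subsets of $F_\cZ$. Thus $\Phi(\emptyset)$ is the integrand in \eqref{eq:goal}.

The function $f_\cZ$ is triangle-increasing. Apply Theorem~\ref{thm:inf} to it and to the three classes with the same parity vector as $b-\cl J$. Add the three resulting weightings, average over $J$, and call the result $w^\cZ$, extended by zero outside $F_\cZ$. If $F_\cZ$ is not $\eta$-typical, we set $\Phi(\cZ)=0$ and $w^\cZ=0$ instead. In every case,
\begin{equation}\label{eq:wZ}
\int_{1/2-\tau}^{1/2+\tau}w^\cZ(F)\,dq\le3C.
\end{equation}

\begin{claim}\label{cl:step}
Let $\cZ+P$ be a system obtained from $\cZ$ by adding an object $P$, and assume that $F_{\cZ'}$ is $\eta$-typical for every $\cZ'\subseteq\cZ+P$.
\begin{enumerate}
\item[(a)] If $\partial P$ is not in the span of $\{\partial P'\colon P'\in\cZ\}$, then $\Phi(\cZ+P)-\Phi(\cZ)\le w^\cZ(P)$.
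\item[(b)] If $\cC\subseteq\cZ$ consists of two $4$-cycles and at most five other arcs, and $\partial\cC=\partial P$, then
\[\Phi(\cZ+P)-\Phi(\cZ)\le w^\cZ(P)+O\big(w^{\cZ-\cC}(P\cup\cC)\big).\]
\end{enumerate}
\end{claim}

\begin{proof}
Choose $J\subseteq\cZ$ and $y\in\{\emptyset,P\}$ uniformly, and let $S\subseteq F_\cZ$ have law $\nu_q^{b-\cl J}$ conditioned on $S\cap P=y$. Then $\Phi(\cZ+P)=\EE\max\{f_\cZ(S),f_\cZ(S\oplus P)\}$, while $\EE f_\cZ(S)\le\Phi(\cZ)+w^\cZ(P)$ by Theorem~\ref{thm:inf}(i). It remains to bound the probability that $f_\cZ(S\oplus P)>f_\cZ(S)$. In case (a), parity forces $f_\cZ(S\oplus P)=0$.

In case (b), each subfamily $J_2\subseteq\cC+P$ has a partner $J_2'\subseteq\cC+P$ of the same class such that exactly one of the two contains $P$. To find it, reverse the status of every member of $\cC+P$ and then adjust the number of $4$-cycles to restore the size modulo $3$. Put $S_0=S\setminus P$. The event in question implies that, for some $J_2$,
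\begin{equation}\label{eq:partner}
f_{\cZ-\cC}(S_0\cup J_2)\ne f_{\cZ-\cC}(S_0\cup J_2').
\end{equation}
Now $S_0$ is a $q$-random subset of $F_{\cZ+P}$ conditioned to have class $b-\cl{J_0}-\cl{J_1}$, where $J_0\subseteq\cZ-\cC$ and $J_1\subseteq\cC+P$ are uniform. Fix $J_1$ and $J_2$. If $\partial J_1+\partial J_2$ is not spanned by the parity vectors of $\cZ-\cC$, then both sides of \eqref{eq:partner} vanish. Otherwise, the parity vector of $S_0\cup J_2$ has the same law as that of $b-\cl{J_0}$. Theorem~\ref{thm:inf}(ii), with $Y=P\cup\cC$, then bounds the probability of \eqref{eq:partner} by $w^{\cZ-\cC}(Y)$.
\end{proof}

Similarly, let $Q_1,Q_2$ be edge-disjoint $4$-cycles. Since $f$ vanishes outside the class $b$, only subfamilies of the same class as $J$ matter in the definition of $\Phi(\{Q_1,Q_2\})$. The two parts of Theorem~\ref{thm:inf} therefore give
\begin{equation}\label{eq:start}
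\Phi(\{Q_1,Q_2\})-\Phi(\emptyset)\le O\big(w^\emptyset(Q_1\cup Q_2)\big).
\end{equation}

\subsubsection{A random system}

We would like to make a $\rho$-random set of single edges optional. To apply Claim~\ref{cl:step}, we must first install arcs that join the ends of these edges.

Let $m=\lceil n^{1/5}\rceil$ and write each vertex $u$ in base $m$, with digits $u_1,\dots,u_5$. A \emph{type} is a pair of vertices differing in exactly one digit. A \emph{tree type} joins a vertex $u\ne0$ to the vertex obtained by changing its first non-zero digit to zero. These form a spanning tree of $V$. Let $V_i=\{u\colon u_1=\dots=u_i=0\}$.

The \emph{route} of a pair $uv$ is obtained by lowering the digits of $u$, and separately those of $v$, one at a time from left to right to their digitwise minimum. It is a path from $u$ to $v$ consisting of at most five types. Suppose that a given type lies on the route of $uv$. Then there are $O(1)$ possibilities for $(u_j,v_j)$ at the digit where its ends differ, and $O(m)$ at each other digit. So each type lies on $O(m^4)$ routes. By Chernoff's inequality, a.a.s.
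\begin{equation}\label{eq:congestion}
\text{each type lies on the routes of $O(d/m)$ edges of $G$.}
\end{equation}

For a small absolute constant $c>0$, we fix a \emph{bundle} of $s=\lfloor cd/m\rfloor$ arcs of $F$ joining the ends of each type. We also fix a \emph{stock} of $4$-cycles of $F$, with $\lfloor cd\rfloor$ chosen through each vertex. All of these can be taken edge-disjoint. Indeed, if each were chosen uniformly, then by Lemma~\ref{lem:arcs} each edge would be used at most $1/16$ times in expectation. So at least $16k$ edges are needed to meet all the candidates for any $k$ of the required arcs. These candidates thus include $4k$ edge-disjoint ones, and Theorem~\ref{thm:AH} applies.

Let $\lambda=\log^2n$. Our random system starts with two cycles chosen uniformly from the stock and grows in seven stages. To \emph{sample} a bundle is to add each of its arcs independently with probability $\lambda/s$. Each object that may be added is assigned a set of \emph{closing types}.
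\begin{itemize}
\item In the first stage, we sample the bundles of the tree types. The only closing type of such an arc is its own type.
\item For $i=4,3,2,1,0$ in turn, we sample the bundles of the remaining types $uv$ inside $V_i$. Let $u',v'$ be obtained from $u,v$ by changing digit $i+1$ to zero. The closing types are those of $uu'$, $u'v'$, $v'v$ that have distinct ends. They were sampled at earlier stages, and each type closes at most $5m$ types of the present stage.
\item In the last stage, each edge of $F$ that is not yet in an object is added, as a single edge, with probability $\rho$. Its closing types are those on its route.
\end{itemize}
Call the final system $\cZ^*$. For small $\rho$, the next two claims imply \eqref{eq:goal} and hence Theorem~\ref{thm:main}.

\begin{claim}\label{cl:loss}
$\displaystyle\int_{1/2-\tau}^{1/2+\tau}\big(\EE\Phi(\cZ^*)-\Phi(\emptyset)\big)\,dq\le O(C\rho)+o(1)$.
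\end{claim}

\begin{claim}\label{cl:base}
$\EE\Phi(\cZ^*)=1-o(1)$, uniformly for $|q-1/2|\le\tau$.
\end{claim}

\subsubsection{Proof of Claim~\ref{cl:loss}}

The stock consists of $\Theta(N)$ edge-disjoint cycles, so by \eqref{eq:wZ} and \eqref{eq:start} the initial pair contributes $o(1)$. Fix a stage, and let $\pi\in\{\lambda/s,\rho\}$ be the probability with which its objects are added. For $t\in[0,1]$, let $\cZ$ be the system obtained by completing the earlier stages and using probability $t\pi$ in this one. Summing over the objects $P$ of the stage, we have
\begin{equation}\label{eq:derivative}
\frac d{dt}\EE\Phi(\cZ)=\frac\pi{1-t\pi}\sum_P\EE\big[(\Phi(\cZ+P)-\Phi(\cZ))\,1(P\subseteq F_\cZ)\big].
\end{equation}
With probability $1-O(n^{-10})$, every edge has at most $\eta D/2$ neighbours in objects of $\cZ$ (by Lemma~\ref{lem:sparse}), and $\cZ$ contains at least $\lambda/2$ arcs from each bundle of an earlier stage. The failure of this event contributes $o(1)$ to \eqref{eq:derivative}. When it holds, the typicality assumption of Claim~\ref{cl:step} is satisfied.

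Suppose that $P$ has $k$ closing types. Let $\cC$ range over the $\Theta(N^2s^k)$ families consisting of two cycles from the stock and one arc from the bundle of each closing type. After the first stage, $\cZ$ contains at least $(\lambda/2)^k$ of these families, and we average Claim~\ref{cl:step}(b) over them. In the first stage, either $\cZ$ contains at least one, and we sum over them, or Claim~\ref{cl:step}(a) applies because the tree types form a tree.

Let $\cZ^\circ$ be generated in the same way as $\cZ$, but without the two initial cycles. For any fixed system $\mathcal A$ edge-disjoint from $\cC$, comparing the two product formulas gives
\[\Pr(\cZ=\mathcal A+\cC)\le O\big((\lambda/s)^kN^{-2}\big)\Pr(\cZ^\circ=\mathcal A).\]
It follows that \eqref{eq:derivative} is at most
\begin{equation}\label{eq:cost}
O(\pi)\sum_P\Big(\EE w^\cZ(P)+\mathop{\rm avg}_\cC\EE w^{\cZ^\circ}(P\cup\cC)\Big)+o(1),
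\end{equation}
with an extra factor of $\lambda$ in front of the sum in the first stage.

Now consider the total coefficient of the weight of a given edge in \eqref{eq:cost}. The edge lies in at most one $P$, and in at most one member of a bundle or of the stock. In the first six stages, there are $O(nms)$ objects $P$ and each type closes $O(ms)$ of them. The coefficient is then
\[O\big(\lambda\pi(1+m+nms/N)\big)=O(\lambda^2m^2/d)=o(1),\]
since $d\ge\sqrt n$. In the last stage, there are $O(N)$ objects and, by \eqref{eq:congestion}, each type closes $O(s)$ of them. The coefficient is then $O(\rho)$. Integrating over $t$ and $q$ and using \eqref{eq:wZ} proves the claim. \qed

\subsubsection{Proof of Claim~\ref{cl:base}}

Split the single edges of $\cZ^*$ uniformly at random into sets $Z_1,Z_2$, and let $S$ be the random set in the definition of $\Phi(\cZ^*)$. It is enough to find, with probability $1-o(1)$, a triangle packing of $U\cup S\cup Z_1\cup Z_2$ that covers $U\cup S$.

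Let $\kappa$ be small in terms of $\eta_0$. By Lemma~\ref{lem:pad} below, we may assume that, outside a $2\kappa$-random set of edges, $S$ agrees with an unconditioned $q_0$-random subset of $F_{\cZ^*}$, where $|q_0-1/2|\le2\tau$. Thus, apart from this exceptional set and the arcs of $\cZ^*$, the edges of $F$ fall independently into $Z_1,Z_2,S$ with probabilities $\rho/2,\rho/2,(1-\rho)q_0$. By Lemma~\ref{lem:sparse}, we may assume that every edge has at most $\eta_0D$ neighbours that are exceptional or in arcs of $\cZ^*$, and at most $D/10$ neighbours in $Z_1\cup Z_2$.

Put $r=\sigma+(1-2\sigma)(1-\rho)q_0\ge0.4$. Apply Lemma~\ref{lem:isolated} with $\e=\eta_0$ to each of the following three counts. Every edge of $H$ that is deviant for none of them lies in
\begin{itemize}
\item $(r^2\pm O(\eta_0))D$ triangles whose other two edges are in $U\cup S$;
\item at least $\rho^2D/5$ triangles whose other two edges are in $Z_i$, for $i=1,2$.
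\end{itemize}
Moreover, only boundedly many deviant edges lie within distance two of any edge. Every edge of $H$ lies in at least $\sigma^2D/2$ triangles whose other two edges are in $U$. So we can greedily cover the deviant edges of $U\cup S$ by edge-disjoint triangles of this kind. Let $A$ be the rest of $U\cup S$. Each edge of $A$ has lost only boundedly many triangles.

We now apply Theorem~\ref{thm:DP}, regarding triangles as triples of edges. Let $M=(r^2\pm O(\eta_0))D$ be the largest number of triangles of $A$ on an edge. Let $\cH_1$ consist of the triangles of $A$ together with, for each $a\in A$, enough triangles on $a$ with two edges in $Z_1$ to raise its degree to $M$. This is possible as $\eta_0$ is much smaller than $\rho^2$. Let $\cH_2$ consist of the triangles with one edge in $A$ and two in $Z_2$. The edges of $Z_1\cup Z_2$ have degree at most $D/10\le M$ in these hypergraphs. The theorem gives a packing that covers $A$, as required. \qed

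\section{Influences via transference}

In this section, we prove Theorem~\ref{thm:inf}. Let $F$ be $\eta$-typical and let $g\colon2^F\to\mathbb R$. Norms and expectations are taken with respect to $\mu_q$, where $1/3\le q\le2/3$. For $Y\subseteq F$, let $\nabla_Yg(S)=g(S\cup Y)-g(S\setminus Y)$. Write $\hat g(T)$, for $T\subseteq F$, for the coefficients of $g$ in the usual orthonormal $q$-biased Fourier basis, and let
\[\Inf_a(g)=\sum_{T\ni a}\hat g(T)^2=q(1-q)\|\nabla_ag\|^2,\qquad I(g)=\sum_{a\in F}\Inf_a(g).\]

We shall compare the sensitivity of $g$ to triangles with its sensitivity to longer cycles. A \emph{triple} $K=(W_0,W_1,W_2)$ consists of closed walks of lengths $9$, $4$, and $4$. It is \emph{proper} if they are vertex-disjoint cycles. By our bounds on walks, $G$ contains $O(d^{17})$ triples and each edge lies in $O(d^{17}/N)$ of them. Splitting a walk at a repeated vertex shows that each edge lies in only $o(d^{17}/N)$ improper triples. For $J\subseteq\{0,1,2\}$, let $W_J$ be the sum modulo $2$ of the edges of the walks $W_j$ with $j\in J$, and put
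\[h_K(g)=\sum_J\EE\big[|g(S)-g(S\oplus W_J)|^2\,1(\cl{S\oplus W_J}=\cl S)\big].\]
The \emph{triangle energy} and the \emph{cycle energy} of $g$ are
\[\Et(g)=\frac1D\sum_t\|\nabla_tg\|^2\qquad\text{and}\qquad\Ec(g)=\frac N{d^{17}}\sum_Kh_K(g),\]
where the sums are over the triangles and the proper triples of $F$, respectively.

\begin{lemma}\label{lem:russo}
If $g\colon2^F\to\{0,1\}$ is triangle-increasing, then $\Et(g)\le\frac d{dq}\EE g+O(\eta)I(g)+1$.
\end{lemma}

\begin{lemma}\label{lem:transfer}
For every $\e>0$, there are $C_1,\eta_1,\tau>0$ such that if $F$ is $\eta_1$-typical and $|q-1/2|\le2\tau$, then every $g\colon2^F\to\mathbb R$ satisfies $\Ec(g)\le C_1\Et(g)+\e I(g)$.
\end{lemma}

\subsection{Deducing Theorem~\ref{thm:inf} from Lemmas~\ref{lem:russo} and~\ref{lem:transfer}}

Theorem~\ref{thm:inf} concerns a single class $b$, while the lemmas concern the whole cube. We pass between the two using a random map that corrects the class of a set.

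Let $\kappa>0$ be sufficiently small in terms of $\eta$, and define $q_0$ by $q=\kappa+(1-2\kappa)q_0$. Assign the edges of $F$ independently to $X_1,X_2,F'$ with probabilities $\kappa,\kappa,1-2\kappa$. Let $R$ be a uniformly random subset of $X_1\cup X_2$. We say that these choices \emph{succeed} if $F'$ is $2\eta$-typical and each of $X_1$ and $X_2\setminus R$ contains at least $(\kappa/2)^4d^4/(20n)$ arcs between any two vertices, equal or not. By Lemmas~\ref{lem:arcs} and~\ref{lem:sparse} and the bounded differences inequality, they succeed with probability $1-O(n^{-10})$.

In that case, choose a uniformly random root in $V$ and, independently for each $v\in V$, a uniformly random arc $P_v\subseteq X_1$ from $v$ to the root. Call an ordered pair $(Q_1,Q_2)$ of edge-disjoint $4$-cycles of $X_2$ \emph{active} in a set if the intersection of that set with $Q_1\cup Q_2$ is one of $\emptyset$, $Q_1$, and $Q_1\cup Q_2$. Choose uniformly a pair that is active in $R$. There are at least $c\kappa^8d^8$ such pairs, for an absolute $c>0$. We call the collection of all these choices the \emph{pad}. Its law does not depend on $q$.

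Given $S\subseteq F'$, define $S^*\subseteq F$ in two steps. First, take the symmetric difference of $S\cup R$ with all the $P_v$ for which the degree parity of $v$ in $S\cup R$ disagrees with $b$. Second, put $(Q_1,Q_2)$ into the one of its three active states that makes the size agree with $b$ modulo $3$. Then $\cl{S^*}=b$ and $S^*\cap F'=S$, and $S^*\setminus F'$ depends on $S$ only through $\cl S$.

\begin{lemma}\label{lem:pad}
Let $S$ be a $q_0$-random subset of $F'$, and let $y\subseteq Y\subseteq F$ with $|Y|\le30$. Conditioned on $Y\subseteq F'$ and $S\cap Y=y$, the law of $S^*$ is within total variation distance $O_\kappa(1/N)$ of $\nu_q^b$ conditioned to meet $Y$ in $y$.
\end{lemma}

\begin{proof}
Fix $X=(X_1,X_2)$ and the arcs $P_v$. Let $\mu_X$ be the product measure with bias $q_0$ on $F'$ and $1/2$ elsewhere, so that $\EE_X\mu_X=\mu_q$. The first step acts on $R\cap X_1$ as an affine projection onto a coset of the cycle space of the connected graph $X_1$. So it produces each set $A$ with the right parity vector with probability $2^{n-1}\mu_X(A)$.

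Now let $\cl A=b$, and let $k(A)$ be the number of pairs active in $A$. Given one such pair, $A$ has three preimages under the second step. They have the same measure as $A$, and each has $k(A)\pm O(d^8/N)$ active pairs. Hence the probability that the pad succeeds, this pair is chosen, and $S^*=A$ is at most
\begin{equation}\label{eq:padlaw}
\min\left\{\frac{1+O_\kappa(1/N)}{k(A)},\ \frac1{c\kappa^8d^8}\right\}\Omega\,\mu_X(A).
\end{equation}
Sum over the pairs, average over $X$, and use \eqref{eq:equi}. This shows that $S^*=A$ with probability at most $(1+O_\kappa(1/N))\nu_q^b(A)$, which proves the lemma for $Y=\emptyset$. In general, the same calculation applies to the coordinates outside $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inf}]
Define $g\colon2^{F'}\to\{0,1\}$ by $g(S)=f(S^*)$, and set $g=0$ if the pad fails. Adding a triangle does not change the class, so $g$ is triangle-increasing. We compute its influences and energies with bias $q_0$, taking $\Inf_a(g)=0$ for $a\notin F'$, and write $\EE_*$ for expectation over the pad. We first show that
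\begin{equation}\label{eq:self}
\EE_*I(g)\le C_0\,\EE_*\Ec(g)+O_\kappa(1),
\end{equation}
where $C_0$ is an absolute constant.

For a triple $K$ in $F$, let $\delta_K$ be the $\nu_q^b$-measure of the sets $A$ such that, for some $J$, the set $A\oplus W_J$ has class $b$ and a different value of $f$. Lemma~\ref{lem:pad}, with $Y$ the edge set of $K$, gives
\begin{equation}\label{eq:deltaK}
\delta_K\le O\big(\EE_*[h_K(g)1(K\subseteq F')]\big)+O_\kappa(1/N).
\end{equation}
For $a=uv\in F'$, let $K_a$ be the triple formed by the closed walk $a+P_u+P_v$ and the chosen cycles $Q_1,Q_2$. Then $(S\oplus a)^*=S^*\oplus W_J$ for one of the sets $W_J$ of this triple.

Fix a possible value $K$ of $K_a$, and suppose that it has $j$ distinct edges other than $a$. Given $X$, the required root and two arcs are chosen with probability $O(n\kappa^{-8}d^{-8})$. Moreover, the $j$ edges must lie in $X_1\cup X_2$, and the contribution of such $X$ to $\EE_X\mu_X(A)$ is $O(\kappa^j)\mu_q(A)$. By the second bound in \eqref{eq:padlaw},
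\[\Pr(K_a=K,\ S^*=A)\le O\big(\kappa^{j-16}Nd^{-17}\big)\nu_q^b(A).\]
Since $j=16$ for proper triples, we obtain
\[\EE_*I(g)\le O(Nd^{-17})\Big(\sum_{K\text{ proper}}\delta_K+\kappa^{-16}\sum_{K\text{ improper}}\delta_K\Big).\]
Now substitute \eqref{eq:deltaK}. As $h_K(g)=O(\sum_{a\in K}\Inf_a(g))$, the improper triples contribute $o(1)\EE_*I(g)+o(1)$. This proves \eqref{eq:self}.

Apply Lemma~\ref{lem:transfer} with $\e=1/(4C_0)$, and take $\eta\le\eta_1/2$ small in terms of $C_0C_1$. Lemmas~\ref{lem:russo} and~\ref{lem:transfer}, applied in $F'$, turn \eqref{eq:self} into
\[\EE_*I(g)\le2C_0C_1\,\EE_*\frac d{dq_0}\EE g+O_\kappa(1)\qquad(|q_0-1/2|\le2\tau).\]
Since $0\le\EE g\le1$, the integral of $\EE_*I(g)$ over this range is bounded.

Finally, let $w_a=C_2(\EE_*\Inf_a(g)+1/N)$ for a large constant $C_2$. Condition on $Y\subseteq F'$ and $S\cap Y=y$. Replacing $y$ by $y'$ changes $g$ with probability $O(\sum_{a\in Y}\EE_*\Inf_a(g))$. By Lemma~\ref{lem:pad}, the conditional means of $f$ given $y$ and given $y'$ therefore differ by at most $w(Y)$, which gives (i). If $\cl y=\cl{y'}$, the replacement changes $S^*$ by exactly $y\oplus y'$, which gives (ii).
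\end{proof}

\subsection{Proof of Lemma~\ref{lem:russo}}

As $\nabla_tg$ takes values in $\{0,1\}$, we have $\|\nabla_tg\|^2=\EE\nabla_tg$. Adding the edges of $t$ one at a time gives $\EE\nabla_tg=\sum_{a\in t}\EE[\lambda_{a,t}\nabla_ag]$. Here $\lambda_{a,t}\in[0,9]$ is the indicator of a particular state of $t\setminus a$, normalized to have mean $1$. Let $\xi_a=D^{-1}\sum_{t\ni a}(\lambda_{a,t}-1)$. By typicality and Russo's formula $\frac d{dq}\EE g=\sum_a\EE\nabla_ag$,
\[\Et(g)\le\frac d{dq}\EE g+O(\eta)I(g)+\sum_a\EE[\xi_a\nabla_ag].\]
Let $\psi_a=\min\{1,(|\xi_a|/\eta-1)^+\}$. Since $|\xi_a|(1-\psi_a)\le2\eta$, it remains to bound $\sum_a\EE[\xi_a\psi_a\nabla_ag]$. Each $\lambda_{a,t}-1$ has mean zero and depends only on $t\setminus a$, so this sum is at most
\[O(1/D)\sum_{a,a'}\EE|\nabla_{a'}(\psi_a\nabla_ag)|,\]
where $a,a'$ range over pairs of edges in a common triangle of $F$.

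Changing the status of $a'$ changes $\psi_a$ by $O(1/(\eta D))$, and this contributes $o(1)I(g)$ in total. The remaining contribution arises when $\psi_a>0$ and $\nabla_{a'}\nabla_ag\ne0$. Consider then the four sets that agree with $S$ outside $\{a,a'\}$. All of them have $|\xi_a|>\eta/2$. Since $g$ is Boolean, both $a$ and $a'$ are pivotal at one of them. So the remaining contribution is at most
\[O(1/D)\sum_{a'}\EE\big[|\nabla_{a'}g|\cdot\#\{\text{neighbours $a$ of $a'$ with }|\xi_a|>\eta/2\}\big].\]
By Lemma~\ref{lem:isolated}, this is $o(1)I(g)+o(1)$. \qed

\subsection{Dense models}

We use the following form of the counting lemma of Conlon, Gowers, Samotij, and Schacht \cite[Theorem~1.6 and Proposition~4.2]{CGSS}. For every $\ell\ge3$ and $\gamma>0$, there is an $\e>0$ such that, for every $c>0$, the following holds a.a.s.\ when $np^2\to\infty$. Take disjoint sets $V_1,\dots,V_\ell$ of equal size at least $cn$. Between each cyclically consecutive pair, take an $(\e,p)$-regular subgraph of $G$ of density $d_j\ge\gamma p$. Then these subgraphs contain $(1\pm\gamma)\prod_jd_j|V_j|$ cycles with one vertex in each set.

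\begin{lemma}\label{lem:model}
For every $\gamma>0$, there is a $k_0$ such that the following holds a.a.s. Every colouring of $G$ with seven colours admits an equipartition $V_1,\dots,V_k$ of $V$, with $k\le k_0$, such that for $\ell\in\{3,4,9\}$ the sequence of colours on a uniformly random labelled $\ell$-cycle of $G$ is within total variation distance $\gamma$ of the following model. Choose $i_1,\dots,i_\ell\in\{1,\dots,k\}$ independently and uniformly. Then, independently for each $j$ modulo $\ell$, take the colour of a random edge of $G$ between $V_{i_j}$ and $V_{i_{j+1}}$, or a fixed colour if $i_j=i_{j+1}$.
\end{lemma}

\begin{proof}
Apply the sparse regularity lemma of Kohayakawa and R\"odl to all colours simultaneously. Fix a sequence of colours. Discard the tuples of parts that involve a repeated part, an irregular pair, or a pair that is too sparse in the relevant colour, and apply the counting lemma to the rest. With suitable parameters, the number of cycles with this sequence is at least $(P-\gamma7^{-10})d^\ell$, where $P$ is its probability in the model. There are a.a.s.\ $(1+o(1))d^\ell$ labelled $\ell$-cycles in all, so these lower bounds imply the bound on total variation.
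\end{proof}

\subsection{Proof of Lemma~\ref{lem:transfer}}

We choose $\beta$ small in terms of $\e$, then $\delta$ small in terms of $\beta$, and then $\eta=\eta_1$ small in terms of $\delta$.

\subsubsection{Two reductions}

Each of the forms $\|\nabla_tg\|^2$ and $h_K(g)$ involves a set $Y$ of at most $17$ edges, and is unchanged if we add to $g$ a function that does not depend on those edges. It is therefore a sum of terms $\hat g(T)\hat g(T')$, over pairs $T,T'$ that agree outside $Y$ and both meet $Y$. The coefficients are bounded and Lipschitz in $q$. Changing each coefficient by at most $\xi$ changes the form by $O(\xi)\sum_{a\in Y}\Inf_a(g)$, and hence changes either energy by $O(\xi)I(g)$.

This has two consequences. First, since $\tau$ may be chosen last, it is enough to treat $q=1/2$. Second, we may prescribe which vertices have large degree in the graphs $T$ in the Fourier support. To see this, let
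\[\alpha_x(T)=\frac\pi2\min\Big\{1,\Big(\frac{\deg_T(x)}{\beta d}-1\Big)^+\Big\},\qquad \hat g_B(T)=\hat g(T)\prod_{x\in B}\sin\alpha_x(T)\prod_{x\notin B}\cos\alpha_x(T)\]
for $B\subseteq V$. Then
\[\sum_B\hat g_B(T)\hat g_B(T')=\hat g(T)\hat g(T')\prod_x\cos(\alpha_x(T)-\alpha_x(T')),\]
and the product is $1-o(1)$ when $|T\oplus T'|\le17$. So $\sum_BI(g_B)=I(g)$, and the same identity holds for both energies up to an error of $o(1)I(g)$.

We may therefore assume that $\|g\|=1$ and that, for some $B\subseteq V$, every $T$ with $\hat g(T)\ne0$ has degree at least $\beta d$ on $B$ and at most $2\beta d$ off $B$. Writing $I=I(g)$, we have
\begin{equation}\label{eq:B}
|B|d\le2I/\beta.
\end{equation}

We regard $g$ as a unit vector in $(\mathbb C^2)^{\otimes F}$ and use the Pauli matrices. Thus $\sX_a$ reverses the status of $a$, $\sZ_a$ multiplies by $-1$ when $a\in S$, and $\sY_a=i\sX_a\sZ_a$. These are Hermitian involutions, and those belonging to different edges commute. For a triangle $t=\{a,b,c\}$, direct calculation gives
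\begin{align}
\|\nabla_{\{a,b\}}g\|^2&=2\langle g,(1-\sX_a\sX_b+\sY_a\sY_b+\sZ_a\sZ_b)g\rangle,\label{eq:pair}\\
\|\nabla_tg\|^2&=2\langle g,(1+\sZ_a\sZ_b+\sZ_b\sZ_c+\sZ_c\sZ_a)(1-\sX_a\sX_b\sX_c)g\rangle.\label{eq:tri}
\end{align}

\subsubsection{Case 1: $|B|\ge\delta n$}

Given an operator $M$ on boundedly many coordinates, expand it in tensor products of $1,\sX,\sY,\sZ$. Replacing $(\sX_a,\sY_a,\sZ_a)$ by a vector $r_a=(x_a,y_a,z_a)\in\mathbb R^3$ gives a multi-affine function, the \emph{symbol} of $M$. With $\theta_a=x_a+iy_a$, the symbol of the operator in \eqref{eq:tri} is
\begin{equation}\label{eq:symbol}
2\big(1+z_az_b+z_bz_c+z_cz_a-\mathrm{Re}\,\theta_a\theta_b\theta_c\big).
\end{equation}
If all $z_a=0$ and $|\theta_a|=1$, then the symbol of any $M$ equals $\langle\phi,M\phi\rangle$, where $\phi(S)=\prod_{a\in S}\theta_a$.

We turn $g$ into a random colouring, whose six colours are the vectors $\pm3e_1,\pm3e_2,\pm3e_3$ in $\mathbb R^3$. Let $\Pi_{\pm3e_j}$ be the projection onto the $\pm1$ eigenspace of the $j$th of $\sX,\sY,\sZ$. Then $\frac13\sum_r\Pi_r=1$ and $\frac13\sum_rr\Pi_r=(\sX,\sY,\sZ)$. So we may choose a colouring $(r_a)_{a\in F}$ with probability $\langle g,\bigotimes_a\frac13\Pi_{r_a}g\rangle$, and $\langle g,Mg\rangle$ is then the expected value of the symbol of $M$. We give the edges of $G\setminus F$ the seventh colour $0$.

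Although the colours have length $3$, their averages are essentially confined to the unit ball. For a unit vector $u$ and $\xi=n^{-1/8}$, the positive operator $\frac13\sum_re^{\xi u\cdot r}\Pi_r$ has norm at most $1+\xi+9\xi^2$. Hence, for any $A\subseteq F$,
\[\EE\exp\Big(\xi\sum_{a\in A}u\cdot r_a\Big)\le e^{(\xi+9\xi^2)|A|},\quad\text{so}\quad\Pr\Big(\sum_{a\in A}u\cdot r_a>|A|+10\xi|F|\Big)\le e^{-\xi^2|F|}.\]
As $\xi^2|F|/n\to\infty$, we may take a union bound over a $(1/n)$-net of vectors $u$ and over all pairs of vertex sets. So, with probability $1-o(1)$, the mean colour of $G$ between any two disjoint sets of linear size has length at most $1+o(1)$.

Fix such a colouring and apply Lemma~\ref{lem:model} with $\gamma=\eta$. Let $r_{ij}=(\theta_{ij},z_{ij})\in\mathbb C\times\mathbb R$ be the mean colour between $V_i$ and $V_j$, with $r_{ii}=0$. At a cost of $o(1)$, we may assume that $|r_{ij}|\le1$. Symbols are multi-affine, and only an $O(\eta)$ proportion of the triangles and triples of $G$ leave $F$. So the average of a symbol over the triangles or proper triples of $F$ is within $O(\eta)$ of its \emph{model average}, in which the vertices receive independent uniform indices and an edge with indices $i,j$ receives $r_{ij}$. Put
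\[\zeta=\EE_{i,j,l}(1-\mathrm{Re}\,\theta_{ij}\theta_{jl}\theta_{li})\ge0.\]
Since $\EE z_{ij}z_{jl}=\EE_j(\EE_iz_{ij})^2\ge0$, the model average of \eqref{eq:symbol} is at least $2\zeta$.

We claim that the model average of the symbol of $h_K$ is $O(\sqrt\zeta)$. Write $\approx$ for equality up to an average error of $O(\sqrt\zeta)$. We have $\EE(1-|\theta_{ij}|)\le\zeta$. Hence $z_{ij}\approx0$, and we may replace each $\theta_{ij}=\theta_{ji}$ by a nearest point of the unit circle. Also, $\theta_{ij}\theta_{jl}\theta_{li}\approx1$. Fixing a suitable $l$ gives $\theta_{ij}\approx u_iu_j$, where $u_i=\overline{\theta_{il}}$. Substituting back gives $(u_iu_ju_l)^2\approx1$, and fixing suitable $j$ and $l$ shows that $u_i^2$ is approximately constant. This constant is within $O(\sqrt\zeta)$ of a cube root of unity $\omega$. Hence $u_i\approx\varepsilon_i\omega^2$ for some signs $\varepsilon_i$, and
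\[r_{ij}\approx(\omega\varepsilon_i\varepsilon_j,0).\]
For the vectors on the right, $\phi(S)$ depends only on the class of $S$, so $h_K(\phi)=0$ and the symbol vanishes. The claim follows because the symbol is Lipschitz.

Averaging over the colouring, we obtain $\EE\zeta=O(\Et(g)/N+\eta)$ and $\Ec(g)=O(N)(\EE\sqrt\zeta+\eta)$. Therefore,
\[\Ec(g)\le O(N)\sqrt{\Et(g)/N+\eta}\le C_1\Et(g)+\tfrac12\e\beta\delta N\]
for a suitable $C_1$. By \eqref{eq:B}, the last term is at most $\e I/2$.

\subsubsection{Case 2: $|B|<\delta n$}

Let $F_0$ be the set of edges of $F$ avoiding $B$. For $x\in B$, let $d_x$ be the number of edges of $F$ from $x$ to $V\setminus B$, and let $j_x(T)$ be the number of these that lie in $T$. Put
\[\Sigma_0=\sum_{a\in F_0}\Inf_a(g),\qquad\Sigma_1=\sum_T\hat g(T)^2\sum_{x\in B}\min\{j_x(T),d_x-j_x(T)\}.\]
Dropping the indicator in the definition of $h_K$ gives $h_K(g)\le4\sum_T\hat g(T)^2\#\{J\colon|T\cap W_J|\text{ is odd}\}$. These parities do not change if we add a cut to $T$. Add the cut determined by the vertices $x\in B$ with $j_x(T)>d_x/2$. Since each edge lies in $O(d^{17}/N)$ triples, and $e_G(B)=O(\delta|B|d)$ by (G2), we get
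\begin{equation}\label{eq:upper}
\Ec(g)=O(\Sigma_0+\Sigma_1+\delta|B|d).
\end{equation}
We shall bound $\Sigma_0$ using the triangles with no vertex in $B$, and $\Sigma_1$ using those with exactly one.

For $a\in F_0$, let $m_aD$ be the number of triangles of $F$ on $a$ whose third vertex is in $B$. Write $B_y=N_G(y)\cap B$. By (G2), $\sum_y|B_y|^2=O(\delta d^2|B|)$, and so
\[D^2\sum_{a\in F_0}m_a^2\le\sum_y\|A(G[N_G(y)])1_{B_y}\|_2^2=O\Big(\sum_y\big(p^2d|B_y|^2+D|B_y|\big)\Big)=O(\delta D^2d|B|).\]
Since $\Inf_a(g)\le1$, the Cauchy--Schwarz inequality and \eqref{eq:B} give
\begin{equation}\label{eq:ma}
\sum_{a\in F_0}m_a\Inf_a(g)=O(\sqrt{\delta/\beta})I=O(\beta)I.
\end{equation}

Consider first the triangles $t\subseteq F_0$. By telescoping, $\nabla_tg$ differs from $\sum_{a\in t}\nabla_ag$ by a function of squared norm $O(\sum_{a\ne b\in t}\|\nabla_a\nabla_bg\|^2)$. By \eqref{eq:link}, a set of $j\le2\beta d$ vertices of $L_x$ spans $O(\beta Dj)$ edges. Applying this to the edges of $T$ at each $x\notin B$, we see that these errors sum to $O(\beta D)I$. Next, \eqref{eq:link} shows that every induced subgraph of a link has least eigenvalue at least $-3\eta D$. Grouping the cross terms by their common vertex, we get
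\[\sum_{t\subseteq F_0}\Big\|\sum_{a\in t}\nabla_ag\Big\|^2\ge D\sum_{a\in F_0}(1-7\eta-m_a)\|\nabla_ag\|^2.\]
Together with \eqref{eq:ma}, this yields
\begin{equation}\label{eq:S0}
\Sigma_0=O(\Et(g)+\beta I).
\end{equation}

Now let $x\in B$, and let $L$ be the subgraph of $L_x$ induced by the $d_x$ edges from $x$ to $V\setminus B$. Sum \eqref{eq:pair} over the edges $ab$ of $L$. The terms $\langle\sY_ag,\sY_bg\rangle$ and $\langle\sZ_ag,\sZ_bg\rangle$ contribute at least $-O(\eta Dd)$, by the bound on the least eigenvalue. The operator $1-\sX_a\sX_b$ multiplies $\hat g(T)$ by $2$ if $T$ contains exactly one of $a,b$, and by $0$ otherwise. By \eqref{eq:link} again,
\[\sum_{ab\in E(L)}\|\nabla_{\{a,b\}}g\|^2\ge4p\sum_T\hat g(T)^2j_x(T)(d_x-j_x(T))-O(\eta Dd).\]
If $d_x\ge d/2$, then $4pj(d_x-j)\ge D\min\{j,d_x-j\}$. The other vertices of $B$ have at least $d/3$ neighbours in $B$, so they contribute only $O(e_G(B))$ to $\Sigma_1$. Finally, if $c\in F_0$ completes the triangle $t=\{a,b,c\}$, then $\|\nabla_{\{a,b\}}g\|^2=O(\|\nabla_tg\|^2+\Inf_c(g))$. Summing over $x$ and using \eqref{eq:ma}, we find that
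\begin{equation}\label{eq:S1}
\Sigma_1=O\big(\Et(g)+\beta I+\delta|B|d\big).
\end{equation}
By \eqref{eq:B}, $\delta|B|d\le\beta I$. Hence \eqref{eq:upper}, \eqref{eq:S0}, and \eqref{eq:S1} give $\Ec(g)=O(\Et(g)+\beta I)$, which is at most $C_1\Et(g)+\e I/2$ for large $C_1$. This completes the proof. \qed

\section{Applications}

\subsection{Preliminaries}

Near the threshold, $G$ is not typical, so we first dispose of the edges that lie in an unusual number of triangles.

\begin{lemma}\label{lem:clean}
For all $\eta,\Delta>0$, there is a $K$ such that the following holds a.a.s. Call an edge \emph{poor} if it lies in fewer than $K$ triangles of $G$. If $L\subseteq G$ has maximum degree at most $\Delta$, then the edges of $G\setminus L$ that are not poor can be partitioned into triangles and an $\eta$-typical graph.
\end{lemma}

\begin{proof}
Call an edge \emph{unusual} if it does not lie in $(1\pm\eta/2)D$ triangles of $G$. We claim that, for some $K_0=K_0(\eta)$, a.a.s.\ fewer than $K_0$ unusual edges lie within distance two of any edge. If $D>\log^2n$, there are a.a.s.\ none.

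Otherwise, such a collection of $K_0$ edges lies in a vertex set $W$ obtained from an edge by adding at most $2K_0$ vertices, each adjacent to two earlier ones. The expected number of such sets is $O_{K_0}(n^2D^{2K_0})$. For each pair in $W$, count the outside vertices whose neighbourhood in $W$ is exactly that pair. These counts are independent of $G[W]$ and jointly multinomial, with means $(1+o(1))D$. By (G1), they differ from the corresponding codegrees by $O_{K_0}(1)$. The usual exponential moment bound shows that $K_0$ given counts all deviate from $D$ by at least $\eta D/4$ with probability at most $(2e^{-c\eta^2D})^{K_0}$. The claim follows for large $K_0$.

Let $K=4K_0+2\Delta+1$. Delete $L$ and the poor edges, and then cover the remaining unusual edges greedily by edge-disjoint triangles. At all times, every edge has fewer than $K$ deleted or covered neighbours, so this is possible. Each remaining edge keeps at least $(1-\eta)D$ triangles. By (G2), every vertex is incident to an edge lying in at least $D/2$ triangles of $G$, so no vertex becomes isolated.
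\end{proof}

The next lemma repairs divisibility. From now on, $\eta_0$ is the constant from Theorem~\ref{thm:main}, and we assume that the conclusion of that theorem holds.

\begin{lemma}\label{lem:repair}
Let $H$ be $(\eta_0/2)$-typical, and let $R\subseteq H$ contain at most $\eta_0D/10$ neighbours of each edge. Then there is a random set $L\subseteq H$ such that $H\setminus L$ has a triangle decomposition with probability at least $1-n^{-10}$. Moreover, $|L\oplus R|\le2\,\odd(H\setminus R)+8$, and each edge lies in $L\oplus R$ with probability $O(1/d)$.
\end{lemma}

\begin{proof}
Pair up the vertices of odd degree in $H\setminus R$, and join each pair by an independent uniformly random arc of $H$. Let $R'$ be the symmetric difference of $R$ and these arcs. Then $H\setminus R'$ has even degrees. By Lemmas~\ref{lem:arcs} and~\ref{lem:sparse}, it is $(3\eta_0/4)$-typical with probability at least $1-n^{-10}$. In that case, delete from it, one after the other, at most two random $4$-cycles through a fixed vertex to make it divisible. The result is $\eta_0$-typical, so Theorem~\ref{thm:main} applies. The last assertion follows from Lemma~\ref{lem:arcs}.
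\end{proof}

\subsection{Packings with a linear leave}

\begin{proof}[Proof of Theorem~\ref{thm:pack}]
The lower bound is the parity bound. For the upper bound, fix $0<\eta\le\eta_0/2$ and apply Lemma~\ref{lem:clean} with $L=\emptyset$ to obtain an $\eta$-typical graph $H$. If $D>\log^2n$, there are a.a.s.\ no poor edges. Otherwise, their expected number is $O(ND^Ke^{-D})=n^{3/2+o(1)}e^{-D}$, which is $o(n)$ because $D\ge(1/2+\e)\log n$. So a.a.s.\ $\odd(H)\le\odd(G)+o(n)$.

Let $R$ be a maximal matching in $H$ among its vertices of odd degree. The vertices of odd degree in $H\setminus R$ form an independent set in $H$. Since $G\setminus H$ has maximum degree at most $3\eta d$, (G2) shows that there are at most $4\eta n$ of them. Lemma~\ref{lem:repair} now gives a packing of $G$ whose leave has at most $\odd(G)/2+8\eta n+o(n)$ edges. As $\eta$ was arbitrary, the theorem follows.
\end{proof}

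\subsection{Exact and fractional decompositions}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
Now $D\ge(3/2+\e)\log n$, so the same calculation shows that a.a.s.\ there are no poor edges. Part (i) then follows from Lemma~\ref{lem:clean} and Theorem~\ref{thm:main}, since deleting triangles preserves divisibility.

For part (ii), it suffices by Lemma~\ref{lem:clean} to find a fractional decomposition of an $(\eta_0/2)$-typical graph $H$. Suppose there is none. By Farkas' lemma, there is a weighting $y\colon H\to\mathbb R$ with $y(H)<0$ and $y(t)\ge0$ for every triangle $t$ of $H$. Normalize it so that $\sum_a|y_a|=1$. Let $R$ be a $\rho$-random subset of the edges of positive weight, where the constant $\rho<1$ is given by Lemma~\ref{lem:sparse} with $\e=\eta_0/10$. Let $L$ be given by Lemma~\ref{lem:repair}, with $L=R$ if that lemma does not apply. With probability $1-o(1)$, the graph $H\setminus L$ is decomposable and so has non-negative weight. Hence $\EE y(H\setminus L)\ge-o(1)$. On the other hand,
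\[\EE y(H\setminus L)=y(H)-\rho\,\frac{1+y(H)}2+o(1)\le-\frac\rho2+o(1),\]
a contradiction.
\end{proof}

\section{Concluding remarks}

\subsection{Larger cliques}

The counting lemma of \cite{CGSS} holds for $K_r$ whenever $p\ge Cn^{-2/(r+1)}$. Up to a logarithmic factor, this is also the point at which every edge lies in a copy of $K_r$, so one may hope that the method extends to $K_r$-decompositions. We do not claim such a result. Degrees would have to be controlled modulo $r-1$, whereas both our pad and our optional arcs use linear algebra over $\mathbb F_2$.

\subsection{Finding the decomposition}

Our argument shows that two families of subgraphs intersect because each has measure greater than $1/2$. It gives no efficient way of finding a common member. It would be interesting to know whether the packing in Theorem~\ref{thm:pack} can be found in polynomial time when $p=n^{-1/2+o(1)}$.

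\end{document}
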